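\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\Ss}{\mathcal S}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\mathbf p}
\newcommand{\bP}{\mathbf P}
\newcommand{\inn}{{\rm in}}
\newcommand{\out}{{\rm out}}
\newcommand{\WF}{{\rm WF}_A}
\newcommand{\Ad}{{\rm Ad}\,}
\newcommand{\supp}{{\rm supp}\,}

\begin{document}
\title{Scattering Implies Particle Production for General Massive Spectra in Three and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Aks has shown that a neutral scalar particle in four dimensions cannot scatter without producing further particles, provided its elastic amplitude is analytic in a sufficiently large domain. Such domains are not available for a general particle spectrum. We prove that scattering implies production in every space-time dimension $d\geq3$, for bosons of arbitrary masses and spins: if two-particle scattering is non-trivial, then in every interval of sufficiently high energies some two-particle collision yields at least four particles. No dispersion relations are used. The proof rests on a unique continuation theorem for three-particle amplitudes, and on Borchers' commutation relations, which connect these amplitudes with production amplitudes at infinite energy. We assume locality, Poincar\'e covariance, a mass gap and asymptotic completeness.
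\end{abstract}

\section*{Introduction}

Aks' theorem~\cite{Aks} states that a neutral scalar particle in four space-time dimensions either does not scatter or produces further particles. It is the usual explanation of why interacting models with purely elastic scattering are found only in two dimensions. The argument continues the elastic amplitude in both Mandelstam variables and compares its double discontinuity in two channels; see \cite{Dragt,CSZ,GS} for later work. The analyticity which this requires has been derived from the axioms for pion-like spectra~\cite{Martin}. With unequal masses, weakly bound states or heavy stable particles, even dispersion relations at fixed momentum transfer are not known to hold. To our knowledge, no proof from the axioms covers this situation.

We give a proof which needs no relations among the masses and works in every dimension $d\geq3$. It has three steps. First, if two particles scatter, then a $3\to3$ amplitude is non-zero, because a particle leaving one collision can enter another. Second, a $3\to3$ amplitude which is non-zero at one generic configuration cannot vanish on any open part of the physical region. Third, at high energies this amplitude is determined by a production amplitude. The second step is false in two dimensions, and it is of independent interest.

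The third step uses modular theory. Borchers' commutation relations~\cite{Borchers} give the modular objects of a wedge a geometric action on the translations. Mund extended them to sectors with braid group statistics~\cite{Mund09}, on the way to the CPT theorem for such particles~\cite{Mund10}. In the CPT theorem all particles of a process are crossed at once. Here we use Borchers' relations to cross only the fast ones.

Several ingredients have predecessors. The first step is a form of Hepp's theorem on one-particle singularities~\cite{Hepp}, and the overall strategy is familiar from tree diagrams. Lemma~\ref{causal} is a macrocausality statement in the spirit of \cite{BEG72,Iag}. Bros and Mund have shown that particles with braid group statistics scatter at all angles and energies~\cite{BM}, a two-particle relative of our second step. Crossing was proved for four particles in~\cite{BEG65} and for five in~\cite{Bros}. Its modular origin has been advocated by Schroer~\cite{Schroer}, and crossed amplitudes of the kind met below were proposed in~\cite{CGHM}. We prove the microlocal version that we need. Reeh--Schlieder approximants with controlled norms were used in scattering theory by Duell~\cite{Duell}.

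Our result is qualitative: it gives neither the energy above which production must occur nor a lower bound on its probability. The particles are created by local Bose operators, so braid group statistics is not covered. In view of~\cite{BM}, an extension to that case would show that braid group statistics forces particle production.

\section{General Setting, Assumptions and Results}

The framework is a local net of von Neumann algebras on $d$-dimensional Minkowski space, $d\geq3$, acting in a Hilbert space $\HH$. The net is covariant under a unitary representation $U$ of the connected Poincar\'e group, with $U(x)=e^{i(x^0H-\mathbf x\cdot\bP)}$. There is an invariant unit vector $\Om$, cyclic for the algebra of every wedge. On $\Om^\perp$ the energy is positive and the mass operator is bounded below by some $m>0$.

Let $\HH_\mu$ be the eigenspace of the mass operator for an eigenvalue $\mu>0$, let $E_\mu$ be its projection, and put $\HH_1=\bigoplus_\mu\HH_\mu$. We identify $\HH_\mu$ with the space of square integrable wave functions on the mass shell, with values in a representation $\KK_\mu$ of the rotation group. A local operator $A$ is said to \emph{interpolate} $\mu$ if $\mu$ is isolated in the mass spectrum of $A\Om$. We assume that each $\KK_\mu$ is finite-dimensional, and that the vectors $E_\mu A\Om$ with interpolating $A$ are total in $\HH_\mu$. If the net consists of Bose fields with internal symmetries, this admits heavy particles which are stable because of their charge.

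Haag--Ruelle theory~\cite{Araki,BS} provides scattering states $(\psi_1\times\dots\times\psi_n)^{\inn/\out}$, $\psi_i\in\HH_1$. They have the scalar products and the transformation law of Fock space. We assume asymptotic completeness: together with $\Om$, the incoming states span $\HH$, and so do the outgoing ones. Two-particle scattering is called \emph{trivial} if $(\psi\times\psi')^\inn=(\psi\times\psi')^\out$ for all $\psi,\psi'\in\HH_1$.

\begin{Thm}[Scattering Implies Production]\label{main}
Suppose that two-particle scattering is non-trivial. Then there is a number $s_0$ with the following property. For every open interval $I\subset(s_0,\infty)$ there is an incoming two-particle state, with squared total mass in $I$, which is not orthogonal to the outgoing states of four or more particles.
\end{Thm}

The proof passes through amplitudes with equally many incoming and outgoing particles. Let $n=2$ or $3$, let $A_i$ interpolate $\mu_i$ for $i=1,\dots,2n$, and put
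\[
\psi_i(f)=f(\bP)E_{\mu_i}A_i\Om,\qquad f\in C_c^\infty(\RR^{d-1}).
\]
We call such vectors \emph{regular}. The \emph{amplitude} of these operators is the distribution $\Ss$ in $k=(\bp_1,\dots,\bp_{2n})$ given by
\[
\Ss(f_1\otimes\dots\otimes f_{2n})=\big\langle(\psi_{n+1}(\bar f_{n+1})\times\dots\times\psi_{2n}(\bar f_{2n}))^\out,(\psi_1(f_1)\times\dots\times\psi_n(f_n))^\inn\big\rangle .
\]
It is bounded by a constant times $\prod\|f_i\|_\infty$. We write $p_i$ for the on-shell momentum over $\bp_i$, and $v_i=\bp_i/p_i^0$ for its velocity. A configuration $k$ is \emph{generic} if the incoming velocities are distinct, the outgoing velocities are distinct, and no non-empty proper subset of the $p_i$ satisfies energy-momentum conservation. Let $\Sigma$ be the manifold of generic configurations which conserve the total energy-momentum.

\begin{Thm}[Unique Continuation]\label{ucp}
For $n=2,3$, the set $\Sigma\cap\supp\Ss$ is open and closed in $\Sigma$. For $n=3$ it is either empty or all of $\Sigma$.
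\end{Thm}

The second alternative does occur:

\begin{Prop}[Double Scattering]\label{double}
If two-particle scattering is non-trivial, then $\Sigma\cap\supp\Ss\neq\emptyset$ for some amplitude with $n=3$.
\end{Prop}

To relate these amplitudes to production, we introduce
\[
P=(H-\bP^1)/m,\qquad Q=(H+\bP^1)/m,\qquad U(a,b)=e^{i(aP+bQ)} .
\]
Then $P,Q\geq0$, and $PQ\geq1$ on $\Om^\perp$. The values of $P,Q$ at a momentum $p_i$ are denoted $P_i,Q_i$. Let $\MM$ be the algebra of the wedge $x^1>|x^0|$, and $\MM(a,b)=\Ad U(a,b)\,\MM$. This algebra decreases when $a$ increases or $b$ decreases. Let $\Delta,J$ be the modular objects of $(\MM,\Om)$, and put $V(u)=\Delta^{i(\log u)/2\pi}$ for $u>0$. Borchers' theorem~\cite{Borchers} states that
\begin{equation}\label{borchers}
V(u)U(a,b)V(u)^*=U(a/u,ub),\qquad JU(a,b)J=U(-a,-b).
\end{equation}
Both $V(u)$ and $J$ commute with the translations along the edge of the wedge. Hence they commute with the mass operator and preserve $\HH_1$. The operator $V(u)$ multiplies the spectral values of $P$ by $u$ and those of $Q$ by $1/u$, while $J$ preserves them. We do not need to know that $V(u)$ is a boost.

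Fix $\eps=10^{-4}$. Let $\HH_+$ and $\HH_-$ be the spectral subspaces $P<\eps$ and $Q<\eps$. They consist of particles moving fast to the right and to the left, respectively, and no particle belongs to both. The Fock products therefore define isometries
\[
\HH_+\otimes\HH_-\to\HH,\qquad \xi\otimes\eta\mapsto(\xi\times\eta)^{\inn/\out}.
\]

Now take six interpolating operators and a configuration $k_0$ with $v_2\neq v_3$, $v_4\neq v_5$, $Q_2+Q_3<\eps/2$ and $Q_6<\eps/2$. Conservation laws are not imposed on $k_0$. For test functions supported near $k_0$, put
\[
\xi=(\psi_4(\bar f_4)\times\psi_5(\bar f_5))^\out,\quad \eta=\psi_6(\bar f_6),\quad
\xi'=\psi_1(f_1),\quad \eta'=(\psi_2(f_2)\times\psi_3(f_3))^\inn .
\]
For small $u,u'>0$ define
\begin{align*}
T(u,u')&=\big\langle(V(u)\xi\times\eta)^\out,\,(V(u')\xi'\times\eta')^\inn\big\rangle,\\
T^\times(u,u')&=\big\langle(V(u')J\xi'\times\eta)^\inn,\,(V(u)J\xi\times\eta')^\out\big\rangle .
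\end{align*}
Both are linear in each $f_i$, bounded by $C\prod\|f_i\|_\infty$, and continuous in $u,u'$. The first will turn out to be a $3\to3$ amplitude. The second is the overlap of an incoming two-particle state with an outgoing state of at least four particles. We join them into one distribution in $(u,u',k)$ near $(0,0,k_0)$:
\[
\TT=\begin{cases}T(u,u')&\text{if }u,u'>0,\\ -T^\times(-u,-u')&\text{if }u,u'<0,\\ 0&\text{if }uu'<0.\end{cases}
\]
The point $u=u'=0$ corresponds to infinite energy. The analytic wave front set $\WF$ is recalled in the Appendix.

\begin{Prop}[Crossing Relation]\label{cross}
The covector $du+du'$ at the point $(0,0,k_0)$ does not belong to $\WF(\TT)$.
\end{Prop}

\section{Proofs}

We first need Haag--Ruelle estimates with exponentially small errors. A family of functions $f_\lambda$, $\lambda\geq1$, is called \emph{tame} if the supports lie in a fixed compact set and
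\[
|\partial^\beta f_\lambda|\leq C(C\lambda)^{|\beta|}\qquad\text{for }|\beta|\leq\lambda .
\]
Products of tame families are tame. The test functions which detect $\WF$ may be taken tame, see the Appendix. Throughout, $\lambda$ is large, and the positive constants $C,c$ do not depend on $\lambda$ or on the centres and frequencies of these test functions.

Let $A$ interpolate $\mu$, and put $\omega(\bp)=(\bp^2+\mu^2)^{1/2}$. Let $f$ be supported in a small ball $\VV$, and let $h$ be a cutoff function equal to $1$ on $\omega(\VV)$. We choose them so that $\supp h\times\VV$ meets the spectrum of $A\Om$ only on the mass shell. The Haag--Ruelle operator is
\[
B(t)=\int F_t(x)\Ad U(x)A\,dx,\qquad F_t(x)=(2\pi)^{-d}\int f(\bp)h(p^0)\,e^{it(p^0-\omega(\bp))-ipx}\,dp .
\]
Its energy-momentum transfer lies in $\supp h\times\VV$. It satisfies $B(t)\Om=f(\bP)E_\mu A\Om$ and $\dot B(t)\Om=0$. For disjoint velocity supports, $B_1(t)\cdots B_n(t)\Om$ tends to the scattering states as $t\to\pm\infty$. For fixed $f$ and $h$ we use the standard estimates, with polynomially bounded norms and rapidly decreasing errors~\cite{Araki}. We also use the asymptotic condition~\cite{Buchholz,BS}: for $\Psi$ of bounded energy,
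\begin{equation}\label{lsz}
B(t)^*\Psi\to a^{\out/\inn}(B\Om)\Psi\quad\text{in norm as }t\to\pm\infty,
\end{equation}
where $a^{\out/\inn}$ are the Fock annihilation operators.

\begin{Lem}\label{hr}
Let $f$ and $h$ be tame, and $\gamma>0$. For $r\geq\gamma|t|+\lambda$, the operators $B(t)$ and $\dot B(t)$ differ in norm by at most $Cr^d(C\lambda/r)^{\lfloor\lambda\rfloor}$ from operators localized within distance $r$ of the set $\{t\}\times t\,v(\VV)$. Their norms are at most $C(|t|+\lambda)^d$.
\end{Lem}

\begin{proof}
Let $x$ have distance $\rho\geq r/2$ from this set. The gradient of the phase in $F_t(x)$ has length at least $\rho$. The phase is analytic, and its derivatives of order two and higher are proportional to $t=O(\rho)$. We can therefore integrate by parts with a vector field whose coefficients $a$ obey $|\partial^\beta a|\leq C^{|\beta|+1}\beta!/\rho$.

Suppose that $|\partial^\beta g|\leq G(L\lambda)^{|\beta|}$ up to some order not exceeding $\lambda$, where $L\geq2C$. By Leibniz' rule, $ag$ obeys the same bounds with $G$ replaced by $2^dCG/\rho$. Each integration by parts thus uses up one derivative and gains a factor $C\lambda/\rho$. This gives $|F_t(x)|\leq C(C\lambda/\rho)^{\lfloor\lambda\rfloor}$. Also $|F_t|\leq C$ everywhere, and the same bounds hold for $\partial_tF_t$. Integration over $x$ proves both claims.
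\end{proof}

Translate $B_i(t)$ by a spatial vector $\mathbf x_i$. Suppose that for all $t\leq t_1$ the sets $\mathbf x_i+t\,v(\VV_i)$ have mutual distances at least $c(|t|+K\lambda)$. Since $\dot B_i\Om=0$, the derivative of $B_1(t)\cdots B_n(t)\Om$ is a sum of terms containing a commutator $[\dot B_i,B_j]$. We estimate these by Lemma~\ref{hr} with $r=c(|t|+K\lambda)/5$, and integrate over $t$. For any given $N$ we obtain, if $K$ is large enough,
\begin{equation}\label{cook}
\big\|(B_1\Om\times\dots\times B_n\Om)^\inn-B_1(t_1)\cdots B_n(t_1)\Om\big\|\leq e^{-N\lambda}.
\end{equation}
The same holds for outgoing states. Taking $\mathbf x_i=0$ and $t_1=\mp K\lambda$ gives the following. Let $\Psi$ be a scattering state with tame wave functions and disjoint velocity supports. For every $N$ there is an $R$ such that
\begin{equation}\label{local}
\|\Psi-B\Om\|\leq e^{-N\lambda}\quad\text{for some $B$ localized in }|x|\leq R\lambda,\text{ with }\|B\|\leq e^\lambda .
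\end{equation}

\paragraph{Proof of Theorem~\ref{ucp}.}
To a covector $\zeta=(\zeta_1,\dots,\zeta_{2n})$ at $k$ we attach the world lines
\[
\Gamma_i(t)=(t,\pm\zeta_i+tv_i),
\]
with the upper sign for incoming and the lower sign for outgoing particles. Replacing $\zeta$ by $-\zeta$ reflects all lines in the origin. The covector is conormal to $\Sigma$ if and only if all lines pass through one point.

\begin{Lem}\label{causal}
Let $k\in\Sigma$, and let $\zeta$ not be conormal to $\Sigma$. Suppose that, for some $t_0$, no two incoming lines meet before time $t_0$ and no two outgoing lines meet after time $t_0$. Then $(k,\zeta)\notin\WF(\Ss)$.
\end{Lem}

\begin{proof}
The points $z_i=\Gamma_i(t_0)$ are not all equal. Choose $\delta>0$ small compared with the distances between distinct $z_i$, and then choose the supports of all $f_i$ and $h_i$ small.

Since $\WF$ is conic, it suffices to treat $K\zeta$ for one large $K$. The relevant test functions are tame functions multiplied by $e^{-iK\lambda\zeta_i\cdot\bp_i}$. These factors translate the packets onto the lines $K\lambda\Gamma_i$. By \eqref{cook}, $\Ss$ applied to such a test function equals
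\[
\langle\Om,B_{2n}^*\cdots B_{n+1}^*B_1\cdots B_n\Om\rangle+O(e^{-c\lambda}),
\]
where the incoming operators are taken at time $K\lambda(t_0-\delta)$ and the outgoing ones at time $K\lambda(t_0+\delta)$.

By Lemma~\ref{hr}, each $B_i$ is localized within distance $C\delta K\lambda$ of $K\lambda z_i$, up to an exponentially small error. Operators belonging to distinct points $z_i$ therefore commute up to such errors. Let $G$ be the ordered product of all factors belonging to one of these points. It can be moved to either end of the expectation value. Its energy-momentum transfer is close to a partial sum $q=\sum\pm p_i$, and $q\neq0$ because $k$ is generic. One of $q,-q$ lies outside the closed forward cone. Hence $G\Om=0$ or $G^*\Om=0$, and the expectation value is $O(e^{-c\lambda})$.
\end{proof}

We work in the open set of generic configurations, where $F=\supp\Ss$ is a closed subset of $\Sigma$. Suppose that $F$ is not open in $\Sigma$. Near a boundary point of $F$, take a coordinate ball in $\Sigma\setminus F$ and enlarge it until it touches $F$. This produces an element $(k,\zeta)$ of the exterior normal set $N_e(F)$ which is not conormal to $\Sigma$.

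Among all such elements, choose one with the least number of meeting pairs of lines, counting pairs of incoming and pairs of outgoing lines. Meeting is a closed condition, because the velocities in such a pair are distinct. By minimality, exactly the same pairs meet at all nearby points of $N_e(F)$.

We claim that the incoming lines have at most one meeting point. Otherwise $n=3$ and, after relabelling, $\Gamma_1$ meets $\Gamma_2$ at a point $X$ and meets $\Gamma_3$ at a different point. In particular $X\notin\Gamma_3$. Since $d\geq3$, we can choose a smooth unit vector $\mathbf n(\bp_1,\bp_2)$ orthogonal to $v_1-v_2$. The function $(\zeta_1-\zeta_2)\cdot\mathbf n$ vanishes whenever $\Gamma_1$ and $\Gamma_2$ meet. By fact (c) of the Appendix, its Hamiltonian flow through $(k,\zeta)$ stays in $N_e(F)$ for a short time.

This flow is the cotangent lift of the vector field $\mathbf n\cdot(\partial_{\bp_1}-\partial_{\bp_2})$. It moves $p_1$, preserves $p_1+p_2$, and leaves $\Gamma_3$ fixed. Initially $(\zeta_1,\zeta_2)$ is the differential of the invariant function $-X\cdot(p_1+p_2)$, so $\Gamma_1$ continues to pass through $X$. It also continues to meet $\Gamma_3$. Therefore $p_1$ remains parallel to the plane containing $X$ and $\Gamma_3$. But $p_1^2$ and $p_1\cdot(p_1+p_2)$ are positive constants, and at most two vectors parallel to a given plane satisfy both conditions. This is a contradiction, and the claim follows. In the same way, the outgoing lines have at most one meeting point.

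If one of the two meeting points is absent, Lemma~\ref{causal} applies to $\zeta$. If both are present, then for one of the covectors $\pm\zeta$ the outgoing lines meet no later than the incoming ones, and the lemma applies to that covector. Either case contradicts fact (b) of the Appendix. Hence $F$ is open in $\Sigma$.

It remains to show that $\Sigma$ is connected for $n=3$. At a fixed total energy-momentum above threshold, the momenta of three particles form the boundary of a convex body in $\RR^{2d-2}$. The conserving configurations above both thresholds therefore form a connected manifold. From it one removes the sets where two incoming or two outgoing velocities agree, or where an incoming and an outgoing momentum agree. These have codimension $d-1\geq2$. One also removes the sets where one momentum is the sum of two others, which have codimension $d$. The remainder is connected. \hfill$\square$

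\paragraph{Proof of Proposition~\ref{double}.}
We assume that $\Sigma\cap\supp\Ss=\emptyset$ for all amplitudes with $n=3$, and show that two-particle scattering is trivial. For a rotation invariant subspace $Y\subset\KK_\mu$, let $\HH_Y\subset\HH_\mu$ be the space of $Y$-valued wave functions. We say that scattering \emph{vanishes near} a $2\to2$ configuration if incoming and outgoing states with momenta close to it are orthogonal.

\begin{Lem}\label{free}
Suppose that scattering with one incoming particle in $\HH_Y$ vanishes near every configuration with four distinct velocities. Then $(\psi\times\psi')^\inn=(\psi\times\psi')^\out$ for all $\psi\in\HH_Y$ and $\psi'\in\HH_1$.
\end{Lem}

\begin{proof}
By linearity and density, we may take $\psi,\psi'$ of sharp mass, with small supports around distinct velocities $v,v'$. On the tensor product of the corresponding spectral subspaces, the overlap of outgoing with incoming states is given by a contraction. By hypothesis, it has no matrix elements between disjoint open sets of pairs of momenta. It therefore commutes with $U(x)\otimes1$. So
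\[
\big\langle(U(x)\psi\times\psi')^\out,(U(x)\psi\times\psi')^\inn\big\rangle
\]
does not depend on $x$. Let $x$ be spatial, orthogonal to $v-v'$, and tend to infinity. The two packets then stay far apart at all times. The Haag--Ruelle estimates show that the expression tends to $\|\psi\|^2\|\psi'\|^2$, first for regular vectors and then for all by approximation. Thus equality holds in the Cauchy--Schwarz inequality.
\end{proof}

Let $p=(\mu,\mathbf0)$. Let $\kappa$ be a configuration $p_1+p_2\to p_4+p$, and $\kappa'$ a configuration $p_3+p\to p_5+p_6$, each with four distinct velocities. For one-particle vectors $\psi_i$ supported near $p_i$, put
\[
\Psi=(\psi_1\times\psi_2)^\inn,\quad\Phi=(\psi_5\times\psi_6)^\out,\quad
\chi=a^\out(\psi_4)\Psi,\quad\chi'=a^\inn(\psi_3)\Phi .
\]
Averaging $E_\mu\chi$ over Lorentz transformations near the identity gives smooth wave functions. Let $L(\kappa)\subset\KK_\mu$ be the span of their values at $p$. This span decreases as the neighbourhoods shrink, so it is eventually constant, and we take that constant value. Define $L'(\kappa')$ in the same way from $E_\mu\chi'$.

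By Lorentz covariance, an invariant subspace $Y$ is orthogonal to $L(\kappa)$ if and only if scattering vanishes near $\kappa$ whenever the outgoing particle at $p$ lies in $\HH_Y$. The same holds for $L'(\kappa')$ and the incoming particle at $p$.

\begin{Lem}\label{rescatter}
If
\begin{equation}\label{speeds}
\frac1{1+|v_4|}-\frac{|v_3|}{1+|v_3|}<\frac12,
\end{equation}
then $L(\kappa)$ is orthogonal to every rotation of $L'(\kappa')$.
\end{Lem}

\begin{proof}
Rotate $\kappa'$ so that $v_3$ points nearly in the direction of $v_4$. Outside a proper analytic set of rotations, $v_3$ is not parallel to $v_1$ or $v_2$, and $v_4$ is not parallel to $v_5$ or $v_6$.

We may also assume that $(p_1,\dots,p_6)$ is generic. Indeed, a signed partial sum consists of a part from $\{1,2,4\}$ and a rotated part from $\{3,5,6\}$. Each part has a non-zero spatial component unless it is empty or complete, and a complete part equals $\pm p$. So a non-empty proper partial sum vanishes at most on a proper analytic set of rotations.

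We prove orthogonality for the resulting open set of rotations. It then holds for all rotations, since matrix elements in $\KK_\mu$ are analytic.

Let $\Gamma_i$ be the line of velocity $v_i$ through the origin for $i=1,2,4$, and through $(1,\mathbf0)$ for $i=3,5,6$. Then $\Gamma_3$ misses $\Gamma_1$ and $\Gamma_2$, while $\Gamma_4$ misses $\Gamma_5$ and $\Gamma_6$. Choose $t_3$ slightly below $|v_3|/(1+|v_3|)$, and $t_4$ slightly above $1/(1+|v_4|)$. The segment $\Gamma_3([0,t_3])$ is space-like to the origin, and $\Gamma_4([t_4,1])$ is space-like to $(1,\mathbf0)$. The points $\Gamma_3(t_3)$ and $\Gamma_4(t_4)$ have time difference $t_4-t_3$ and spatial distance close to $t_3+1-t_4$. By \eqref{speeds} they are space-like to each other.

Fix a small $\delta>0$, and regular vectors $\psi_i=B_i\Om$ with small supports. Let $z=(\tau,\mathbf z)$ with $|\mathbf z|\leq\delta\tau$, and put $B_3^z(t)=\Ad U(z)B_3(t-\tau)$. We write $\simeq$ for equality up to $O(\tau^{-\infty})$, uniformly in $\mathbf z$. The incoming packets stay apart for $t\leq-\delta\tau$, so
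\[
(\psi_1\times\psi_2\times U(z)\psi_3)^\inn\simeq B_3^z(-\delta\tau)B_1(-\delta\tau)B_2(-\delta\tau)\Om\simeq B_3^z(t_3\tau)\Psi .
\]
In the second step we used that, for $-\delta\tau\leq t\leq t_3\tau$, the derivative $\dot B_3^z(t)$ commutes with the other two factors up to $O(\tau^{-\infty})$ and annihilates $\Om$. In the same way,
\[
(\psi_4\times U(z)\psi_5\times U(z)\psi_6)^\out\simeq B_4(t_4\tau)U(z)\Phi .
\]
The two scattering states are orthogonal by our assumption. Commuting $B_4(t_4\tau)^*$ with $B_3^z(t_3\tau)$, we find
\begin{equation}\label{pole}
\langle U(z)\chi'_\tau,\chi_\tau\rangle\simeq0,\qquad
\chi_\tau=B_4(t_4\tau)^*\Psi,\quad\chi'_\tau=B_3((t_3-1)\tau)^*\Phi .
\end{equation}
By \eqref{lsz}, $\chi_\tau\to\chi$ and $\chi'_\tau\to\chi'$.

Let $g$ be smooth and supported where the velocity on the shell $\mu$ is less than $\delta/2$. Then
\[
g(\bP)e^{i\tau(H-\omega(\bP))}=\int w(\tau,\mathbf z)\,U(\tau,\mathbf z)\,d\mathbf z ,
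\]
where $w$ is a Klein--Gordon wave packet. It is bounded, and it decreases rapidly in the region $|\mathbf z|\geq\delta\tau$. So \eqref{pole} gives $\langle g(\bP)e^{i\tau(H-\omega(\bP))}\chi',\chi\rangle\to0$. Averaging over $\tau$, the mean ergodic theorem yields $\langle g(\bP)E_\mu\chi',\chi\rangle=0$.

This extends by continuity to all $\psi_i$ with small supports. It therefore survives small Lorentz transformations of $\chi$ and $\chi'$ separately. As $g$ is arbitrary, the averaged wave functions are orthogonal at $p$.
\end{proof}

Suppose now that two-particle scattering is non-trivial. By Lemma~\ref{free}, some amplitude with $n=2$ has support meeting $\Sigma$. Raising the energy at fixed directions in the centre-of-mass frame does not leave $\Sigma$. By Theorem~\ref{ucp}, the support therefore contains open subsets of $\Sigma$ at arbitrarily high energies. After Lorentz transformations, we obtain configurations $\kappa_j$ as above with $L(\kappa_j)\neq0$ and $|v_4|\to1$.

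Let $Y_l$ be the rotation invariant subspace generated by the $L(\kappa_j)$ with $j\geq l$. Since $\KK_\mu$ is finite-dimensional, $Y_l$ equals a fixed $Y\neq0$ for large $l$. For any given $\kappa'$, condition \eqref{speeds} holds for all large $j$. Hence $Y\perp L'(\kappa')$ for every $\kappa'$. By Lemma~\ref{free}, particles in $\HH_Y$ do not scatter. But then $Y\perp L(\kappa_j)$ for all $j$, so $Y=0$. This contradiction proves the proposition. \hfill$\square$

\paragraph{Proof of Proposition~\ref{cross}.}
The proof commutes an operator in $\MM$ with one in $\MM'$, and identifies both orderings with scattering amplitudes. The identification needs three lemmas. The first is Fredenhagen's cluster theorem~\cite{Fred} for wedges.

\begin{Lem}\label{cluster}
If $\alpha>0$, $X\in\MM(a+\alpha,b)$ and $Y\in\MM(a,b+\alpha)'$, then
\[
\|XY\Om\|\leq\|X\Om\|\,\|Y\Om\|+e^{-\alpha}\|X\|\,\|Y\| .
\]
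\end{Lem}

\begin{proof}
After a translation, $Y^*Y\in\MM'$ and $X^*X=\Ad U(\alpha,-\alpha)Z$ with $Z\in\MM$. By \eqref{borchers}, for real $t$,
\[
\|XY\Om\|^2=\big\langle\Delta^{it}Z\Om,\,U(-e^{-2\pi t}\alpha,e^{2\pi t}\alpha)\Delta^{it}Y^*Y\Om\big\rangle .
\]
The right side continues analytically to $0\leq{\rm Im}\,t\leq1/2$, where it remains constant. At $t=i/4$ it equals $\langle\Delta^{1/4}Z\Om,e^{-\alpha(P+Q)}\Delta^{-1/4}Y^*Y\Om\rangle$. The two vectors have norms at most $\|X\|^2$ and $\|Y\|^2$. Their vacuum components contribute $\|X\Om\|^2\|Y\Om\|^2$, and $P+Q\geq2$ on $\Om^\perp$.
\end{proof}

The second lemma is a quantitative Reeh--Schlieder theorem. We write $\hat g(p)=\int g(a)e^{iap}da$.

\begin{Lem}\label{filter}
Let $E>0$ and $\ell\geq2/E$. There is a function $g$ supported in $[\ell,\infty)$ such that
\[
\|g\|_1\leq e^{40E\ell},\qquad|\hat g|\leq2\ \text{ on }[0,\infty),\qquad|\hat g-1|\leq5e^{-E\ell/4}\ \text{ on }[0,E].
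\]
\end{Lem}

\begin{proof}
By scaling, let $E=1$. Put $g_0(a)=e^{-a^2/\ell}\sin(2a)/(\pi a)$. Then $\hat g_0$ is the characteristic function of $[-2,2]$, convolved with a Gaussian of variance $2/\ell$. So $0\leq\hat g_0\leq1$, and $1-\hat g_0\leq2e^{-\ell/4}$ on $[0,1]$. It suffices to approximate $\hat g_0$ on $[0,\infty)$ within $3e^{-\ell}$ by a function $\hat g$, with $g$ of the stated support and norm.

By the Hahn--Banach theorem, the distance from $\hat g_0$ to the set of these $\hat g$ is
\[
\sup_\nu\Big(\Big|\int g_0(a)F(a)\,da\Big|-e^{40\ell}\sup_{a\geq\ell}|F(a)|\Big),\qquad F(z)=\int e^{izp}d\nu(p),
\]
where $\nu$ runs through the measures on $[0,\infty)$ of norm at most $1$. The first term is at most $1$, so we may assume $|F|\leq e^{-40\ell}$ on $[\ell,\infty)$.

The function $F$ is holomorphic and bounded by $1$ in the upper half-plane. For $|a|\leq2\ell$, the harmonic measure of $[\ell,\infty)$ at $a+i\ell$ is at least $\arctan(1/3)/\pi>1/10$. Hence $|F(a+i\ell)|\leq e^{-4\ell}$ there. Also $|g_0(a+i\ell)|\leq e^{3\ell-a^2/\ell}/(\pi\ell)$ for all $a$. Shifting the contour to $\RR+i\ell$ gives $|\int g_0F|\leq2e^{-\ell}$.
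\end{proof}

We use the lemma to move operators. Let $X\in\MM(a,b)$, and let $\xi$ have $P$-spectrum in $[0,E]$. Then $\tilde X=\int g(t)\Ad U(t,0)X\,dt$ lies in $\MM(a+\ell,b)$, and $\tilde X\Om=\hat g(P)X\Om$. Therefore
\begin{equation}\label{move}
\|\tilde X\|\leq e^{40E\ell}\|X\|,\qquad\|\tilde X\Om-\xi\|\leq2\|X\Om-\xi\|+5e^{-E\ell/4}\|\xi\| .
\end{equation}
Using $Q$ in place of $P$, or $\overline{g(-t)}$ in place of $g(t)$, we can move an operator by $\ell$ in either light-like direction in which its algebra $\MM(a,b)$ or $\MM(a,b)'$ decreases. The bounds \eqref{move} are the same.

\begin{Lem}\label{product}
Let $\xi$ have $P$-spectrum and $\eta$ have $Q$-spectrum in $[0,\eps/2]$, both with norm at most $C$. Let $r$ be large, and let $X\in\MM(4r,r)$ and $Y\in\MM(r,4r)'$ have norms at most $e^{r/8}$. If $\|X\Om-\xi\|$ and $\|Y\Om-\eta\|$ are at most $\delta\leq1$, then
\[
\|XY\Om-(\xi\times\eta)^\out\|\leq Cr(\delta+e^{-\eps r}).
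\]
The same holds for $(\xi\times\eta)^\inn$ if $X\in\MM(-4r,-r)'$ and $Y\in\MM(-r,-4r)$.
\end{Lem}

\begin{proof}
Fix $f\in C_c^\infty(-\eps,\eps)$ with $0\leq f\leq1$ and $f=1$ on $[0,\eps/2]$, and write $f=\hat g_1$. Put $\xi_1=f(P)X\Om$ and $\eta_1=f(Q)Y\Om$. These vectors are within $\delta$ of $\xi$ and $\eta$.

For $t=2^jr$ we construct operators $X_t\in\MM(4t,t)$, starting with $X_r=X$. If $r<t\leq e^r$, we move $X$ by $5t$ using \eqref{move} with $E=\eps$. If $t>e^r$, we move in the same way the operator $\int_{-t}^\infty g_1(a)\Ad U(a,0)X\,da$. This operator lies in $\MM(-t,r)$, and maps $\Om$ to $\xi_1+O(1/t)$. In all cases $\|X_t\|\leq e^{t/4}$ and
\[
\|X_t\Om-\xi_1\|\leq\delta_t:=\begin{cases}C(\delta+e^{-\eps r})&\text{if }t\leq e^r,\\ C/t&\text{if }t>e^r.\end{cases}
\]
Construct $Y_t\in\MM(t,4t)'$ for $\eta_1$ in the same way.

Both $X_t$ and $X_{2t}$ lie in $\MM(4t,2t)$, and both $Y_t$ and $Y_{2t}$ lie in $\MM(2t,4t)'$. Apply Lemma~\ref{cluster} to $(X_{2t}-X_t)Y_{2t}$ and to $X_t(Y_{2t}-Y_t)$. This gives
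\[
\|X_{2t}Y_{2t}\Om-X_tY_t\Om\|\leq C(\delta_t+\delta_{2t}+e^{-t}).
\]
Summing over $j$, we see that $X_tY_t\Om$ converges to a vector within $Cr(\delta+e^{-\eps r})$ of $XY\Om$.

To identify the limit, approximate $\xi_1$ and $\eta_1$ by finite sums $\xi_2\in\HH_+$ and $\eta_2\in\HH_-$ of outgoing states of regular vectors with disjoint velocity supports. A particle with $P<\eps$ has $v^1>(1-\eps^2)/(1+\eps^2)$. So the Haag--Ruelle operators for $\xi_2$ at time $5t/m$ lie in $\MM(4t,t)$, up to $O(t^{-\infty})$. Likewise those for $\eta_2$ lie in $\MM(t,4t)'$. Their product applied to $\Om$ tends to $(\xi_2\times\eta_2)^\out$. By Lemma~\ref{cluster}, this vector differs from $\lim X_tY_t\Om$ by at most $C(\|\xi_1-\xi_2\|+\|\eta_1-\eta_2\|)$. Hence the limit is $(\xi_1\times\eta_1)^\out$. The incoming case is symmetric.
\end{proof}

We can now prove the proposition. By fact (a) of the Appendix, applied in the coordinates $(\sqrt Ku,\sqrt Ku',k)$, it suffices to show for one large $K$ that $\TT$ is $O(e^{-c\lambda})$ on the test functions $G(u)G'(u')f_1\otimes\dots\otimes f_6$. Here the $f_i$ are tame, and
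\[
G(u)=e^{-iK\lambda\alpha u-K\lambda(u-y)^2/2},\qquad\tfrac12\leq\alpha\leq2,\quad|y|\leq u_1/2 .
\]
The function $G'$ has the same form with its own $\alpha$ and $y$. The small constant $u_1$ is fixed below. Since $T$ and $T^\times$ are bounded, we may restrict the integrals to $|u|,|u'|\leq u_1$. We choose the constants in the order $C_1,N,\sigma,u_1,K$.

The vectors $\xi$ and $\xi'$ have bounded energy. Approximate them by local operators using \eqref{local}, and move these in both light-like directions by distances proportional to $\lambda$. This gives
\[
B\in\MM(\lambda,0),\quad B'\in\MM(-\lambda,0)',\qquad\|B\|,\|B'\|\leq e^{C_1\lambda},
\]
with $B\Om=\xi+O(e^{-c\lambda})$ and $B'\Om=\xi'+O(e^{-c\lambda})$.

Next approximate $\eta$ by a local operator, using \eqref{local} with $N=2C_1+1$. Put $r=\sigma\lambda$, with $\sigma\geq8C_1$ large. The local operator lies in $\MM(r,-r)'\cap\MM(-r,r)$. Move it by $5r$ in the positive and in the negative $b$-direction, with $E=\eps$. We obtain operators in $\MM(r,4r)'$ and in $\MM(-r,-4r)$. Both have norm at most $e^{r/8}$, and both map $\Om$ to $\eta+O(e^{-N\lambda})$. Do the same for $\eta'$.

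Choose $u_1\leq\min(1,1/4\sigma)$ so small that $V(u)\xi$ and $V(u)\xi'$ have $P$-spectrum in $[0,\eps/2]$ for $u\leq u_1$. Put
\[
X=\int_0^{u_1}\overline{G(u)}\,\Ad V(u)B\,du,\qquad X'=\int_0^{u_1}G'(u)\,\Ad V(u)B'\,du .
\]
By \eqref{borchers}, $X\in\MM(4r,0)$ and $X'\in\MM(-4r,0)'$. Their norms are at most $e^{C_1\lambda}\leq e^{r/8}$. We claim that, for large $K$ and up to errors $O(e^{-c\lambda})$,
\begin{equation}\label{vectors}
\begin{aligned}
X\Om&=\int_0^{u_1}\overline{G(u)}\,V(u)\xi\,du,&X^*\Om&=-\int_0^{u_1}G(-u)\,V(u)J\xi\,du,\\
X'\Om&=\int_0^{u_1}G'(u)\,V(u)\xi'\,du,&X'^*\Om&=-\int_0^{u_1}\overline{G'(-u)}\,V(u)J\xi'\,du .
\end{aligned}
\end{equation}

The left column is immediate. For the right column, write $G(u)=\int g(a)e^{-iau}da$. Then $|g|$ is a Gaussian of mean $K\lambda\alpha$ and variance $K\lambda$. Multiply $g$ by a fixed smooth function which vanishes for $a\leq0$ and equals $1$ for $a\geq1$. This changes $G$ into a function $\tilde G$ which is holomorphic in the lower half-plane and is $O(|u|^{-2})$ at infinity there. On the real line, $|\tilde G-G|\leq Ce^{-K\lambda/10}(1+u^2)^{-1}$. For large $K$, therefore,
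\begin{equation}\label{tails}
\int_{|u|\leq u_1}|\tilde G-G|\,du+\int_{|u|>u_1}|\tilde G|\,du\leq e^{-(C_1+1)\lambda}.
\end{equation}

Since $B\in\MM$, the function $u\mapsto V(u)B^*\Om$ extends boundedly and holomorphically to the lower half-plane. Its value at the negative point $-u$ is $V(u)\Delta^{1/2}B^*\Om=V(u)JB\Om$. Cauchy's theorem gives
\[
\int_0^\infty\tilde G(u)V(u)B^*\Om\,du=-\int_0^\infty\tilde G(-u)V(u)JB\Om\,du .
\]
Together with \eqref{tails}, this is the formula for $X^*\Om$. The formula for $X'^*\Om$ follows in the same way, using the upper half-plane and $\Delta^{-1/2}B'^*\Om=JB'\Om$.

Since $X^*\in\MM$ and $X'\in\MM'$, we have
\[
\langle X\eta,X'\eta'\rangle=\langle X'^*\eta,X^*\eta'\rangle .
\]
Replace $\eta$ and $\eta'$ by their approximants. Next to $X$ and $X^*$ we use those from $\MM(r,4r)'$, and next to $X'$ and $X'^*$ those from $\MM(-r,-4r)$. The error is $O(e^{(2C_1-N)\lambda})=O(e^{-\lambda})$. Lemma~\ref{product} and \eqref{vectors} now identify all four vectors with scattering states. The result is
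\[
\int_0^{u_1}\!\!\int_0^{u_1}\Big(G(u)G'(u')\,T(u,u')-G(-u)G'(-u')\,T^\times(u,u')\Big)\,du\,du'=O(e^{-c\lambda}),
\]
which is the required estimate. \hfill$\square$

\paragraph{Proof of Theorem~\ref{main}.}
By Proposition~\ref{double} and Theorem~\ref{ucp}, there is a $3\to3$ amplitude $\Ss$ whose support contains all of $\Sigma$. Suppose that the theorem is false. Then there are intervals $(s_1,s_2)$, with $s_1$ arbitrarily large, in which no two-particle collision produces four or more particles. We show that $\Ss$ vanishes near a point of $\Sigma$.

On the six mass shells of $\Ss$, choose a configuration $k_0$ with all momenta along the $x^1$-axis. We require the conditions stated before Proposition~\ref{cross}, and in addition
\[
P_2+P_3=P_6,\qquad Q_1=Q_4+Q_5,\qquad Q_2+Q_3\neq Q_6 .
\]
This is achieved by taking $P_2$ and $P_3$ large and generic. For each particle choose finitely many interpolating operators whose wave functions are smooth and span $\KK_{\mu_i}$ near $\bp_i$. They exist because interpolating operators may be averaged over compact parts of the Poincar\'e group. Let $\TT$ be any of the finitely many distributions formed from these operators.

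We first show that $(0,0,k_0)\notin\supp\TT$. Since $\WF(\TT)$ is closed, Proposition~\ref{cross} gives constants $\rho,\beta>0$ such that
\[
d\varphi\quad\text{or}\quad-d\varphi\quad\text{lies outside }\WF(\TT),\qquad\varphi=-u-u'-\beta|k-k_0|^2,
\]
at every point of the box $|u|,|u'|,|k-k_0|\leq\rho$.

Consider the crossed amplitude $T^\times$. The vector $V(u')J\xi'$ lies in $\HH_1$. The vectors $V(u)J\xi$ and $\eta'$ are orthogonal to $\Om$ and $\HH_1$, so each is a superposition of outgoing states with at least two particles. Thus $T^\times$ is the overlap of an incoming two-particle state with outgoing states of at least four particles. The squared mass $s(u',k)$ of the incoming state is continuous and comparable to $1/|u'|$. By conservation of $Q$, we have $|u|\leq C|u'|$ on the support, if $\rho$ is small.

By our supposition, $\TT$ vanishes where $u'<0$ and $s_1<s<s_2$. Let $\TT_1$ be obtained from $\TT$ by discarding the part with $u'<0$ and $s\leq s_1$. Then $\WF(\TT_1)\subset\WF(\TT)$, and $u+u'\geq-C/s_1$ on $\supp\TT_1$. Take $s_1$ so large that $C/s_1<\min(\rho,\beta\rho^2)$.

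If $(0,0,k_0)$ belonged to $\supp\TT_1$, the maximum of $\varphi$ on the support within the box would be non-negative. Since the support lies in $uu'\geq0$, it would be attained at an interior point of the box. This contradicts fact (b) of the Appendix. Consequently $T(u,u')=0$ for all small $u,u'>0$ and all test functions supported near $k_0$.

Next we identify $T$. Let $\Lambda_u$ be the boost which acts on the translations as $V(u)$ does. Then $Z=V(u)U(\Lambda_u)^{-1}$ commutes with all translations and normalizes each $\MM(a,b)$. Say that $v_4^1>v_5^1$. Up to $O(t^{-\infty})$, the Haag--Ruelle operators $B_4(t)$ and $B_5(t)$ lie in a pair of algebras as in Lemma~\ref{cluster}, with $\alpha$ proportional to $t$. So do their images under $\Ad Z$, and so do the Haag--Ruelle operators of regular vectors approximating $Z\psi_4$ and $Z\psi_5$. Comparing the products by Lemma~\ref{cluster}, we get $Z(\psi_4\times\psi_5)^\out=(Z\psi_4\times Z\psi_5)^\out$. Boosts also act factorwise, so
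\[
T(u,u')=\big\langle(V(u)\psi_4\times V(u)\psi_5\times\psi_6)^\out,\,(V(u')\psi_1\times\psi_2\times\psi_3)^\inn\big\rangle .
\]
The $\psi_i$ span dense subsets of the spectral subspaces of fixed neighbourhoods of the $p_i$. The operator $V(u)$ maps such a subspace onto that of the boosted neighbourhood. Hence $\Ss$ vanishes near
\[
(\Lambda_{u'}p_1,p_2,p_3;\ \Lambda_up_4,\Lambda_up_5,p_6)
\]
for all small $u,u'>0$ and all $(p_1,\dots,p_6)$ near $k_0$.

Finally, some of these points lie in $\Sigma$. The conservation laws read
\[
Q_1\,u/u'+u(Q_2+Q_3-Q_6)=Q_4+Q_5,\qquad u'P_1+P_2+P_3=u(P_4+P_5)+P_6 .
\]
For small $u$, the implicit function theorem solves them by small changes of $u/u'$ from $1$ and of $P_6$ from its value at $k_0$. The incoming velocities are then distinct, and so are the outgoing ones. A subset of the momenta which conserves $Q$ must contain all or none of the particles $1,4,5$. So this subset or its complement is contained in $\{2,3,6\}$. No non-empty subset of $\{2,3,6\}$ conserves both $P$ and $Q$. The point is therefore generic, and $\Ss$ vanishes near it. This contradiction proves the theorem. \hfill$\square$

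\appendix
\section{Analytic Wave Front Sets}

Let $w$ be a distribution on an open subset of $\RR^N$. Its analytic wave front set $\WF(w)$ is a closed conic set of non-zero covectors, invariant under analytic changes of coordinates. We use three facts about it.

\medskip\noindent(a) \emph{The Gaussian criterion}~\cite{Delort,Martinez}. Let $\theta\in C_c^\infty$ equal $1$ near $x_0$. Then $(x_0,\zeta_0)\notin\WF(w)$ if and only if
\[
\big|w\big(\theta(x)\,e^{-i\lambda\zeta\cdot x-\lambda(x-y)^2/2}\big)\big|\leq Ce^{-c\lambda}
\]
for all $\lambda\geq1$ and all $(y,\zeta)$ in a neighbourhood of $(x_0,\zeta_0)$.

In our applications $\theta$ is a product, and $w$ is bounded by the product of the supremum norms of the factors. We may then replace each factor of $\theta$ by a tame cutoff which equals $1$ near the centre, at the cost of an error $O(e^{-c\lambda})$. Such cutoffs exist by \cite[Thm.~1.4.2]{Hor}. Their products with the Gaussians are tame, uniformly for bounded $y$ and $\zeta$. This follows from Cauchy's inequalities on polydiscs of radius $|\beta|/\lambda$.

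\medskip\noindent(b) \emph{The Holmgren theorem}~\cite[Thm.~8.5.6 and 8.5.6$'$]{Hor}. For a closed set $F$, the exterior normal set $N_e(F)$ consists of the pairs $(x,d\varphi(x))$, where $x\in F$ and $\varphi$ is a real $C^2$ function with $d\varphi(x)\neq0$ whose restriction to $F$ has a local maximum at $x$. If $(x,\zeta)\in N_e(\supp w)$, then both $(x,\zeta)$ and $(x,-\zeta)$ belong to $\WF(w)$.

\medskip\noindent(c) \emph{The theorem of Bony and Sj\"ostrand}~\cite[Thm.~8.5.9]{Hor}. Suppose that a smooth real function on the non-zero covectors vanishes on $N_e(F)$. Then its Hamiltonian flow through a point of $N_e(F)$ remains in $N_e(F)$ for small times. By multiplying the function with a cutoff, one sees that it need only vanish on $N_e(F)$ near that point.

\begin{thebibliography}{99}
\bibitem{Aks} S.~\O.~Aks, Proof that scattering implies production in quantum field theory, J.\ Math.\ Phys.\ 6 (1965) 516.
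\bibitem{Araki} H.~Araki, \emph{Mathematical Theory of Quantum Fields}, Oxford University Press, 1999.
\bibitem{Borchers} H.-J.~Borchers, The CPT-theorem in two-dimensional theories of local observables, Commun.\ Math.\ Phys.\ 143 (1992) 315.
\bibitem{Bros} J.~Bros, Derivation of asymptotic crossing domains for multiparticle processes in axiomatic quantum field theory, Phys.\ Rep.\ 134 (1986) 325.
\bibitem{BEG65} J.~Bros, H.~Epstein and V.~Glaser, A proof of the crossing property for two-particle amplitudes in general quantum field theory, Commun.\ Math.\ Phys.\ 1 (1965) 240.
\bibitem{BEG72} J.~Bros, H.~Epstein and V.~Glaser, Local analyticity properties of the $n$ particle scattering amplitude, Helv.\ Phys.\ Acta 45 (1972) 149.
\bibitem{BM} J.~Bros and J.~Mund, Braid group statistics implies scattering in three-dimensional local quantum physics, Commun.\ Math.\ Phys.\ 315 (2012) 465.
\bibitem{Buchholz} D.~Buchholz, Harmonic analysis of local operators, Commun.\ Math.\ Phys.\ 129 (1990) 631.
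\bibitem{BS} D.~Buchholz and S.~J.~Summers, Scattering in relativistic quantum field theory: fundamental concepts and tools, arXiv:math-ph/0509047.
\bibitem{CGHM} S.~Caron-Huot, M.~Giroux, H.~S.~Hannesdottir and S.~Mizera, Crossing beyond scattering amplitudes, JHEP 04 (2024) 060.
\bibitem{CSZ} M.~Correia, A.~Sever and A.~Zhiboedov, An analytical toolkit for the S-matrix bootstrap, JHEP 03 (2021) 013.
\bibitem{Delort} J.-M.~Delort, \emph{F.B.I.\ Transformation}, Lecture Notes in Math.\ 1522, Springer, 1992.
\bibitem{Dragt} A.~J.~Dragt, Amount of four-particle production required in $S$-matrix theory, Phys.\ Rev.\ 156 (1967) 1588.
\bibitem{Duell} M.~Duell, Strengthened Reeh--Schlieder property and scattering in quantum field theories without mass gaps, arXiv:1603.07512.
\bibitem{Fred} K.~Fredenhagen, A remark on the cluster theorem, Commun.\ Math.\ Phys.\ 97 (1985) 461.
\bibitem{GS} K.~Ghosh and N.~C.~Sarkar, Particle production in QFT and CFT from locality, arXiv:2612.00234.
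\bibitem{Hepp} K.~Hepp, One-particle singularities of the $S$-matrix in quantum field theory, J.\ Math.\ Phys.\ 6 (1965) 1762.
\bibitem{Hor} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.
\bibitem{Iag} D.~Iagolnitzer, \emph{Scattering in Quantum Field Theories}, Princeton University Press, 1993.
\bibitem{Martin} A.~Martin, Extension of the axiomatic analyticity domain of scattering amplitudes by unitarity I, II, Nuovo Cim.\ A 42 (1966) 930 and 44 (1966) 1219.
\bibitem{Martinez} A.~Martinez, \emph{An Introduction to Semiclassical and Microlocal Analysis}, Springer, 2002.
\bibitem{Mund09} J.~Mund, Borchers' commutation relations for sectors with braid group statistics in low dimensions, Ann.\ Henri Poincar\'e 10 (2009) 19.
\bibitem{Mund10} J.~Mund, The CPT and Bisognano--Wichmann theorems for anyons and plektons in $d=2+1$, Commun.\ Math.\ Phys.\ 294 (2010) 505.
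\bibitem{Schroer} B.~Schroer, Modular wedge localization and the $d=1+1$ formfactor program, arXiv:hep-th/9712124.
\end{thebibliography}
\end{document}
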